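\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}_2}
\newcommand{\wto}{\overset{w}{\longrightarrow}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator*{\argmin}{argmin}

\title{Conformal Invariance of the Planar Random Assignment Problem via Optimal Transport Ranks}
\author{Claude}
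\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When one point is deleted from an assignment problem, the optimal matching changes along an alternating path. For random points in a planar domain and quadratic cost, Caracciolo, Sicuro and Sportiello (2026) showed that these paths form a non-crossing spanning tree. They conjectured that it has the scaling limit of the free uniform spanning tree, so that the branches of its dual become $\SLE$ curves. We prove this conjecture in every bounded convex domain. We also prove a wired counterpart in every Jordan domain: if points may be matched to the boundary, then deleting one point changes the optimal matching along a curve that converges to radial $\SLE$, and all these curves together converge to the wired uniform spanning tree. Our strategy has a parallel in distribution-free testing with optimal transport ranks, where an exact conditional law is combined with the convergence of the empirical rank map. We show that, given the rank map, the tree is \emph{exactly} a weighted uniform spanning tree of a power diagram, for every sample size.
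\end{abstract}

\noindent\textit{Keywords:} Euclidean matching, ground state excitations, loop-erased random walk, multivariate ranks, power diagrams, Schramm--Loewner evolution.

\section{Introduction}

Given a bounded domain $\Omega\subset\R^2$ with uniform distribution $\mu$, distinct points $y_1,\ldots,y_n\in\Omega$, and $X_1,X_2,\ldots\overset{i.i.d.}{\sim}\mu$, consider the permutation
\begin{equation}\label{eq:assign}
\hat\sigma:=\argmin_{\sigma}\sum_{i=1}^n|X_i-y_{\sigma(i)}|^2 .
\end{equation}
This is the quadratic \emph{Euclidean random assignment problem}. In probability and statistical physics, the $y_j$ are usually a second sample and $\hat\sigma$ is the ground state of a disordered system \cite{AKT,AST,CLPS}. In nonparametric statistics they form a fixed grid, and $\hat R_n(X_i):=y_{\hat\sigma(i)}$ is the \emph{multivariate rank} of $X_i$ \cite{DBS,Hallin}. We call the $y_j$ grid points in either case. Our aim is to describe how the optimal matching responds when a single point is moved or deleted.

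On the line the answer is elementary: moving one observation shifts by one the ranks of the observations that it passes. In the plane the change travels along an alternating path, whose route depends on all the data. For two-dimensional spin glasses, numerical work has suggested that ground state excitations may be Schramm--Loewner evolutions \cite{AHHM,BLM}. However, as Caracciolo, Sicuro and Sportiello \cite{CSS} point out, this line of research had not produced a clear example of radial or chordal SLE, even conjecturally. They proposed the assignment problem as one, and conjectured a positive answer to the following question.

\begin{quote}
\emph{Do the alternating paths of the planar random assignment problem have the scaling limit of the uniform spanning tree, with $\SLE$ as the limiting curve?}
\end{quote}

We show that they do. The reason is a finite sample identity: after a suitable conditioning, the alternating paths can be generated by Wilson's algorithm.

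\subsection{Summary of our Contributions}

\subsubsection{Two Assignment Models}\label{sec:models}

\emph{\bf Free model}: Use the $m:=n-1$ sample points $X_1,\ldots,X_{n-1}$. For $j\in[n]:=\{1,\ldots,n\}$, let $M_j$ be their optimal matching with $\{y_k:k\ne j\}$, and let $C_j$ be its cost. Join two grid points if they are partners of the same $X_i$ in two of these matchings. The resulting graph $T_n$ is the tree called $\bar H$ in \cite{CSS}, where it is conjectured to converge to the free uniform spanning tree. For uniformity of notation, put $M_0:=M_1$ and $C_0:=C_1$.

\medskip\noindent
\emph{\bf Reservoir model}: Use $m:=n$ sample points, and fix a non-empty closed set $S\subseteq\Omega^c$, the reservoir. Partial matchings are allowed. A matched pair costs its squared distance, and an unmatched point $x$ of either kind costs $\dist(x,S)^2$. Unless stated otherwise $S=\Omega^c$, so that unmatched points are sent to the boundary, as in \cite{FG}. Let $M_0$ be the optimal matching and $M_j$ the optimal matching after $y_j$ is deleted, with costs $C_0$ and $C_j$. The symmetric difference $M_0\triangle M_j$ is a possibly trivial path starting at $y_j$ (Lemma~\ref{lem:paths}). We denote by $\Delta_j$ the polygonal curve that it traces.

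\subsubsection{From Multivariate Ranks to Spanning Trees}

Deb, Bhattacharya and Sen \cite{DBS} obtain limit theorems for statistics built from \eqref{eq:assign} in two steps. They condition on a symmetric function of the data, the unordered sample, under which the assignment has an exact law. They then identify the limit of this law using only the convergence of the empirical rank map, with no rate \cite[Theorem 2.1]{DBS}.

Our argument has a similar shape, with a coarser symmetric statistic, namely the function which sends $x$ to the rank that \emph{one additional observation} would receive if it fell at $x$. Its level sets are the cells of a power diagram. It turns out that every matched sample point lies on a wall between two cells, and that the occupied walls form a spanning tree with an explicit conditional law. Convergence of the rank map makes the cells small, and nothing else about their shapes is needed.

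\subsubsection{Main results}

\begin{itemize}
\item \textit{Exact conditional law}: Given the power diagram, the tree is a weighted uniform spanning tree. The weight of an edge is the length of the wall divided by the distance between the two grid points (Theorem~\ref{thm:exact}).
\item \textit{Excitations converge to $\SLE$}: In the reservoir model on any Jordan domain, $\Delta_j$ converges to radial $\SLE$, and the family of all the $\Delta_j$ converges to the wired uniform spanning tree (Theorem~\ref{thm:wired}).
\item \textit{The free conjecture}: On any bounded convex domain, $T_n$ converges to the free uniform spanning tree, and the branches of its dual converge to radial $\SLE$ (Theorem~\ref{thm:free}).
\item \textit{General grids}: The grid may be an independent sample, as in \cite{CSS}, or deterministic. For finitely many $\SLE$ branches, weak convergence of its empirical measure to $\mu$ is enough.
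\end{itemize}

Two limits of scope should be noted. We do not treat the free model in non-convex domains. Also, the wired conjecture of \cite{CSS} is posed for a symmetric variant of their model. We prove it for the reservoir model as defined above, and we do not claim that this agrees with their variant in every detail.

\subsection{Related Work}

Most work on \eqref{eq:assign} concerns the optimal cost and the size of the displacements \cite{AKT,AST,CLPS}. The closest paper to ours is \cite{CSS}, which proves that $T_n$ is a non-crossing spanning tree and formulates the conjectures. We know of no earlier scaling limit for this tree or its paths.

Our change of variables is a Euclidean relative of the one used by Mordant \cite{Mordant} for matrices with independent entries. There, shortest path potentials have a density that involves a sum over directed trees. That the rank of a new observation is constant on the cells of a partition is used in conformal prediction \cite{Ndiaye}, and our edge weights are familiar from the Hessian of semi-discrete transport \cite{KMT}.

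The scaling limits of loop-erased walk and of the uniform spanning tree on lattices are due to Schramm \cite{Schramm} and Lawler, Schramm and Werner \cite{LSW}. Yadin and Yehudayoff \cite{YY} extended the first of these to planar graphs on which the walk converges to Brownian motion. Convergence of discrete harmonic functions without regularity of the mesh is proved for orthodiagonal maps in \cite{GJN}, and for more general Tutte embeddings in \cite{BCLR}. Appendix~\ref{sec:aux} adapts this circle of ideas to the form we need. The new contribution is the reduction of the assignment problem to it.

\subsection{Organization}

Section~\ref{sec:bg} describes the limiting objects and the convergence of the rank map. Section~\ref{sec:trees} gives the exact law and the limit of the reservoir model, and Section~\ref{sec:free} treats the free model. Results on walks and trees in power diagrams are in Appendix~\ref{sec:aux}. The statements in the main text are proved in Appendix~\ref{sec:proofs}.

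\section{Background}\label{sec:bg}

We identify $\R^2$ with $\mathbb C$. We write $\D(z,r)$ for an open disc, $\D:=\D(0,1)$, and $\rho(x):=\dist(x,\Omega^c)$. A constant $C$ may change from line to line and never depends on $n$.

\subsection{Continuum Spanning Trees}\label{sec:cont}

Let $\mathcal C$ be the space of planar curves modulo reparametrization, with the metric
\[
\mathsf d(\alpha,\beta):=\inf_{\varphi}\sup_{0\le t\le1}|\alpha(t)-\beta(\varphi(t))|,
\]
where $\varphi$ ranges over the increasing homeomorphisms of $[0,1]$. Let $\mathcal K$ be the space of non-empty compact subsets of $\mathcal C$, with the Hausdorff metric $\mathsf d_H$. Both spaces are complete and separable.

Consider radial $\SLE$ in $\D$ from a uniform boundary point to $0$, and run it backwards. This is a simple curve that meets $\partial\D$ only at its end \cite{LSW,RS}. Let $D$ be a bounded simply connected domain with locally connected boundary. A conformal map $f:\D\to D$ with $f(0)=z$ extends continuously to $\overline\D$ \cite[Theorem 2.1]{Pom}. We call the image of the above curve under $f$ the \emph{$\SLE$ from $z$ in $D$}.

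The \emph{weighted uniform spanning tree} of a finite network gives each spanning tree a probability proportional to the product of its conductances. Wilson's algorithm \cite{Wilson} builds it from a root by adding, for the vertices in any order, the loop-erasure of the network walk stopped on the part already built. Its continuum version is as follows.

\begin{definition}[Continuum branches]\label{def:wilson}
Let $\Omega$ be a Jordan domain, let $z_1,z_2,\ldots\in\Omega$, and put $D_0:=\Omega$. Given the earlier steps, let $\beta_l$ be an $\SLE$ from $z_l$ in $D_{l-1}$, or the constant curve if $z_l\notin D_{l-1}$. Put $D_l:=D_{l-1}\setminus\beta_l$. The branch $\gamma_l$ is $\beta_l$ continued along the earlier arcs to $\partial\Omega$.
\end{definition}

For a discrete tree $T$ wired at $\partial\Omega$, let $\mathcal B(T)\in\mathcal K$ consist of the branches from all its vertices to the boundary, together with the constant curves at the points of $\partial\Omega$. For an unrooted tree $T$, let $\mathcal P(T)\in\mathcal K$ consist of the paths between all pairs of vertices, trivial paths included.

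We write $\mathcal W_\Omega$ and $\mathcal F_\Omega$ for the limits in law of these families for the wired and the free uniform spanning tree of $\delta\mathbb Z^2$ in $\Omega$, as $\delta\to0$. They are the conformally invariant trees of \cite{LSW,Schramm}, with paths recorded as curves rather than as sets. Their existence in $\mathcal K$, for the domains we use, also follows from Appendix~\ref{sec:aux} (see Remark~\ref{rem:lattice}).

\subsection{Convergence of the Empirical Rank Map}

Let $W_2$ be the quadratic Wasserstein distance. Put $\mu_n:=n^{-1}\sum_{i\le n}\delta_{X_i}$ and $\nu_n:=n^{-1}\sum_{j\le n}\delta_{y_j}$.

\begin{assumption}\label{as:grid}
The grid, which may depend on $n$, is deterministic or independent of the sample, and $\lambda_n:=\E W_2^2(\nu_n,\mu)\to0$.
\end{assumption}

For statements about all paths at once, we will also require
\begin{equation}\label{eq:rate}
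\lambda_n(\log n)^8\to0 .
\end{equation}
Since $\E W_2^2(\mu_n,\mu)\le Cn^{-1/2}$ for a compactly supported planar law \cite[Theorem 1]{FoG}, an i.i.d.\ uniform grid satisfies both conditions.

In either model, define
\[
J:=\{j\in[n]:y_j\text{ is matched in }M_0\},\qquad \psi_j:=C_0-C_j .
\]

\begin{lemma}[Alternating paths]\label{lem:paths}
Almost surely, the matchings $M_0,\ldots,M_n$ are unique. The set $M_0\triangle M_j$ is empty if $j\notin J$, and is a single path starting at $y_j$ if $j\in J$. In the reservoir model, $\psi_j\le\dist(y_j,S)^2$, with equality if and only if $j\notin J$.
\end{lemma}

The \emph{sites} are the elements of $[n]$ in the free model, and of $[n]\sqcup S$ in the reservoir model. For $s\in S$, put $y_s:=s$ and $\psi_s:=0$. With $a$ ranging over the sites, define
\begin{equation}\label{eq:Phi}
\Phi(x):=\min_a\big(|x-y_a|^2-\psi_a\big),\qquad P_a:=\{x:\ |x-y_a|^2-\psi_a=\Phi(x)\}.
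\end{equation}
If one more sample point is placed at $x$, the optimal cost becomes $C_0+\Phi(x)$, and the new point is sent to a site $a$ with $x\in P_a$. So the convex cells $P_a$ describe the rank map of a new observation, and $\nabla\Phi(x)=2(x-y_a)$ almost everywhere. The population rank map from $\mu$ to itself is the identity, which corresponds to a constant $\Phi$.

\begin{theorem}\label{thm:rank}
Consider the free model on a bounded convex domain, or the reservoir model on a Jordan domain. Then $\omega_n:=\max_{\overline\Omega}\Phi-\min_{\overline\Omega}\Phi$ satisfies
\[
\E\,\omega_n^4\le C(\lambda_n+n^{-1/2}).
\]
\end{theorem}

The proof is in Section~\ref{sec:pfrank}. By exchangeability, the error of the rank map at a new observation has the same mean as its average error on the sample. The latter is the quantity treated in \cite[Theorem 2.1]{DBS}, and here it can be bounded directly.

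\section{Spanning Trees Based on Optimal Transport}\label{sec:trees}

\subsection{Exact Conditional Distribution}

In this subsection the grid is fixed, and in the reservoir model $S$ is locally finite. For $j\in J$, let $X_{i(j)}$ be the partner of $y_j$ in $M_0$. Let $\pi(j)$ be the site to which $M_j$ sends $X_{i(j)}$, an unmatched point being sent to its nearest point of $S$.

A map from $J$ to the sites is a \emph{forest} if its iterates eventually leave $J$, from every starting point. Forests are the spanning trees of the graph in which all sites outside $J$ are merged into one root. For distinct sites, put
\begin{equation}\label{eq:cond}
c(a,b):=\frac{\mathrm{length}(P_a\cap P_b\cap\Omega)}{|y_a-y_b|}.
\end{equation}
The set $J$ and the numbers $c(a,b)$ are functions of $\psi=(\psi_1,\ldots,\psi_n)$.

\begin{theorem}[Exact law]\label{thm:exact}
The following hold almost surely, for every $n\ge2$.
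\begin{enumerate}
\item[$(1)$] The map $\pi$ is a forest, and $X_{i(j)}\in P_j\cap P_{\pi(j)}$ for all $j\in J$. The matching $M_j$ arises from $M_0$ by moving $X_{i(k)}$ from $k$ to $\pi(k)$, for each $k\in J$ in the orbit $j,\pi(j),\pi^2(j),\ldots$
\item[$(2)$] For every forest $\varpi$,
\[
\P(\pi=\varpi\mid\psi)\ \propto\ \prod_{j\in J}c(j,\varpi(j)).
\]
\item[$(3)$] If $j\in J$ and $c(j,a)>0$, then $P_j$ and $P_a$ have non-empty interiors.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:pfexact}. It splits each matched sample point into a coordinate across its wall and a coordinate along it. The first coordinates determine $\psi$ through a triangular linear system, which produces the denominator in \eqref{eq:cond}. Integrating out the second coordinates produces the numerator. In the free model, part (1) shows that the edges of $T_n$ are the pairs $\{y_j,y_{\pi(j)}\}$.

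\begin{remark}[Connection to distribution-freeness]
The proof also shows that the labelling $i(\cdot)$ is uniform given $(\psi,\pi)$. This is the uniformity that makes optimal transport rank tests distribution-free. Part (2) identifies the further randomness that is left once the rank map is known.
\end{remark}

\subsection{Scaling Limit with a Boundary Reservoir}

We now return to $S=\Omega^c$.

\begin{theorem}[Wired limit]\label{thm:wired}
Consider the reservoir model on a Jordan domain $\Omega$, under Assumption~\ref{as:grid}.
\begin{enumerate}
\item[$(1)$] Fix $z_1,\ldots,z_k\in\Omega$, and let $y_{j_l}$ be a grid point nearest to $z_l$. Then
\[
(\Delta_{j_1},\ldots,\Delta_{j_k})\wto(\gamma_1,\ldots,\gamma_k)\quad\text{in }\mathcal C^k .
\]
In particular, $\Delta_{j_1}$ converges to the $\SLE$ from $z_1$ in $\Omega$.
\item[$(2)$] If \eqref{eq:rate} holds, the family consisting of $\Delta_1,\ldots,\Delta_n$ and the constant curves on $\partial\Omega$ converges in law to $\mathcal W_\Omega$ in $\mathcal K$.
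\end{enumerate}
The same holds if each $\Delta_j$ is replaced by the polygonal curve through its grid points only.
\end{theorem}

The proof is in Section~\ref{sec:pfwired}. Theorem~\ref{thm:exact} turns $\Delta_j$ into a loop-erased random walk, and Theorem~\ref{thm:rank} shows that this walk lives on a fine power diagram. The boundary is absorbing because the cell of a matched grid point cannot reach $\partial\Omega$.

\begin{remark}[Geometry of an excitation]
In the limit, the excitation created at $z$ reaches $\partial\Omega$ at a point distributed according to harmonic measure from $z$. Its Hausdorff dimension is $5/4$, by \cite{Beffara}. Its law is conformally invariant, although neither the uniform distribution nor the quadratic cost is.
\end{remark}

\section{Scaling Limit of the Free Tree}\label{sec:free}

Consider the free model on a convex domain. A \emph{wall} is a set $P_j\cap P_k\cap\overline\Omega$ with $c(j,k)>0$, and a \emph{corner} is a point where three or more cells meet. Erase the $n-1$ walls that correspond to the edges of $T_n$; these carry the sample points. The remaining walls form the planar dual $T_n^*$ of $T_n$. It is a spanning tree of the corners in $\Omega$, wired at $\partial\Omega$.

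\begin{theorem}[Free limit]\label{thm:free}
Consider the free model on a bounded convex domain $\Omega$, under Assumption~\ref{as:grid}.
\begin{enumerate}
\item[$(1)$] Fix $z_1,\ldots,z_k\in\Omega$. The branches of $T_n^*$ from the corners nearest to these points converge jointly in law to $(\gamma_1,\ldots,\gamma_k)$.
\item[$(2)$] If \eqref{eq:rate} holds, then $\big(\mathcal P(T_n),\mathcal B(T_n^*)\big)\wto(\mathcal F_\Omega,\mathcal W_\Omega)$ in $\mathcal K^2$. The limit is the joint scaling limit of the free uniform spanning tree of the square lattice and its dual.
\end{enumerate}
\end{theorem}

For an i.i.d.\ uniform grid, this is the free conjecture of \cite{CSS} on convex domains. The proof is in Section~\ref{sec:pffree}. We first treat $T_n^*$, which is a wired tree, and then recover the paths of $T_n$ from finitely many dual branches.

\begin{remark}[Influence of one observation on the ranks]
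Suppose that $X_n$ in \eqref{eq:assign} is moved from the interior of $P_j$ to the interior of $P_k$. The matching of the other observations changes from $M_j$ to $M_k$. Hence the ranks that change are those along the path of $T_n$ from $y_j$ to $y_k$, and Theorem~\ref{thm:free} describes all such changes at once.
\end{remark}

\appendix
\begin{center}\large\textbf{Appendix}\end{center}

The Appendix has two parts.
\begin{itemize}
\item Appendix~\ref{sec:aux} concerns deterministic power diagrams with small cells. It treats the random walk, its loop-erasure, the wired tree and the free tree, in that order.
\item Appendix~\ref{sec:proofs} proves the results of Sections~\ref{sec:bg}--\ref{sec:free}.
\end{itemize}

\section{Auxiliary Technical Details}\label{sec:aux}

We will use the following \emph{approximation principle} in a complete separable metric space. Suppose that $\xi_{n,k}\wto\xi^{(k)}$ for each $k$, and that
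\[
\lim_{k\to\infty}\limsup_{n\to\infty}\P\big(\dist(\xi_n,\xi_{n,k})>\eta\big)=0\quad\text{for all }\eta>0 .
\]
Then $\xi^{(k)}$ converges in law, and $\xi_n$ has the same limit. This follows from the triangle inequality and the completeness of the Prokhorov metric.

\subsection{Random Walk on a Fine Power Diagram}

An \emph{$\eps$-fine diagram} is a locally finite set of distinct points $y_a$, with weights $\psi_a$, whose cells \eqref{eq:Phi} cover $\R^2$, have non-empty interiors, and satisfy $P_a\subseteq\overline\D(y_a,\eps)$.

Such a diagram carries two dual plane graphs with straight edges \cite{Aur}. The \emph{site graph} joins $y_a$ to $y_b$ when $P_a$ and $P_b$ share a side. The \emph{corner graph} consists of the corners and sides of the cells. Put $Q_v:=P_a$ if $v=y_a$, and $Q_v:=\mathrm{conv}\{y_a:v\in P_a\}$ if $v$ is a corner. The latter is the subdifferential at $v$ of the convex function $(|x|^2-\Phi(x))/2$.

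If $\Gamma$ is either graph, the convex polygons $Q_v$, $v\in\Gamma$, tile the plane, and $Q_v\subseteq\overline\D(v,\eps)$. The segment $e=[v,w]$ is an edge exactly when $Q_v$ and $Q_w$ share a side $e^*$, and then $w-v$ is an outer normal of $Q_v$ along $e^*$. In particular, the length $|e|$ is at most $2\eps$. We give $e$ the conductance $c_\Gamma(e):=|e^*|/|e|$, and call $\Gamma$ an \emph{$\eps$-fine graph}.

We say that a curve \emph{surrounds} $(z,r)$ if, before leaving $\D(z,2r)$, it traces a set that separates $\overline\D(z,r)$ from infinity.

\begin{lemma}\label{lem:walk}
\begin{enumerate}
\item[$(1)$] Let $\Gamma_n$ be $\eps_n$-fine with $\eps_n\to0$, and let $v_n\to z$ be vertices. The interpolated walks $Z_n$ from $v_n$ can be parametrized and coupled so that they converge almost surely, locally uniformly, to a Brownian motion $B$ from $z$.
\item[$(2)$] There are absolute constants $K_0\ge10$ and $p>0$ with the following property. On any $\eps$-fine graph, for any vertex $v$ and any $r\ge K_0\eps$, the walk from $v$ surrounds $(v,r)$ with probability at least $p$.
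\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the usual finite volume energy estimate; see \cite{EGH,GJN}. Let $\Gamma$ be $\eps$-fine, with $\eps\le1/10$ and a vertex at $0$. Fix a real harmonic polynomial $q$. Constants in this proof depend only on $q$.

Let $u$ be the function on the vertices that is discrete harmonic in $\D$ and equals $q$ outside $\D$, and put $h:=q-u$. Write $dh(e):=h(w)-h(v)$ for $e=(v,w)$. The sums below run over the edges with an end in $\D$, each taken with one orientation.

The vector field equal to $v$ on $Q_v$ has as its distributional divergence the non-negative measure with density $|e|$ along each $e^*$. Testing it against a fixed cutoff function that equals $1$ on $\D(0,2)$ gives
\begin{equation}\label{eq:area}
\sum_e|e|\,|e^*|\le C .
\end{equation}
Let $F(v,w)$ be the flux of $\nabla q$ out of $Q_v$ through $e^*$. It is antisymmetric, and $\sum_wF(v,w)=0$ because $q$ is harmonic. Since $e$ is normal to $e^*$ and lies within $3\eps$ of it, we have $|c_\Gamma(e)\,dq(e)-F(e)|\le C\eps|e^*|$. As $h$ vanishes outside $\D$, summation by parts gives
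\[
\sum_ec_\Gamma\,(dh)^2=\sum_ec_\Gamma\,dq\,dh=\sum_e(c_\Gamma\,dq-F)\,dh\le C\eps\Lambda,\qquad \Lambda:=\sum_e|e^*|\,|dh(e)| .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:area}, $\Lambda^2\le C\sum_ec_\Gamma(dh)^2$. Hence $\Lambda\le C\eps$.

For almost every $t$, the polygons met by the vertical line with abscissa $t$ form a doubly infinite path of $\Gamma$. On this path, $|h|$ is at most the sum $N(t)$ of $|dh(e)|$ over the $e^*$ that meet the line. Since $\int N(t)\,dt\le\Lambda$, each interval $[k\sqrt\eps,(k+1)\sqrt\eps)$ contains such a $t$ with $N(t)\le C\sqrt\eps$. Select one for each $k\in\mathbb Z$, and select horizontal lines in the same way.

Stop the walk from $0$ when it leaves $\D$ or its polygon meets a selected line. Until then its polygons stay in one rectangle formed by these lines. So it stops within $C\sqrt\eps$ of $0$, at a vertex where $|h|\le C\sqrt\eps$. Optional stopping gives $|u(0)-q(0)|\le C\sqrt\eps$.

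Now $u(0)$ is the mean of $q$ at the exit point of the walk from $\D$. Take $q=\mathrm{Re}\,z^k$ and $q=\mathrm{Im}\,z^k$ for $k\ge1$. It follows that the exit law converges to the uniform law on $\partial\D$ as $\eps\to0$, uniformly over all $\eps$-fine graphs with a vertex at $0$.

To prove (1), fix $r>0$. Cut the walk at the successive times at which it has moved a distance at least $r$, and let each piece last time $r^2/2$. By scaling and the strong Markov property, the displacements of the pieces converge to i.i.d.\ uniform points on the circle of radius $r$. Each piece has diameter at most $2r+4\eps_n$. Donsker's theorem gives convergence in law to $B$ when $r=r_n\to0$ slowly enough, and Skorokhod's theorem gives the coupling.

For (2), take a smooth curve from $0$ in $\D(0,2)$ that winds around $\overline\D$ and then crosses itself transversally. All curves in a small uniform neighbourhood $O$ of it surround $(0,1)$, and $O$ has positive Wiener measure. If (2) failed, rescaling would produce a sequence of graphs contradicting (1).
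\end{proof}

The last argument has a consequence that we record. Let $\tau$ be a finite stopping time of $B$. By scaling and Blumenthal's law, the motion after $\tau$ almost surely follows rescaled copies of $O$ at arbitrarily small scales. Since $O$ is open, almost surely in the coupling of (1),
\begin{equation}\label{eq:loops}
\begin{gathered}
\text{for every $t>0$ there are arbitrarily small $r$ such that,}\\
\text{for all large $n$, $Z_n[\tau,\tau+t]$ surrounds $(B_\tau,r)$.}
\end{gathered}
\end{equation}

\subsection{Loop-Erased Walk}

We use the following case of \cite[Theorem 1.1]{YY}.

\begin{prop}[Yadin and Yehudayoff]\label{prop:YY}
Let $G$ be a connected weighted graph, drawn in the plane with straight non-crossing edges. Suppose that it has a vertex at $0$, finite degrees, and finitely many vertices in each compact set. Let $\delta_n\to0$. If the walk on $\delta_nG$ from $0$, stopped on leaving $\D$, converges in law in $\mathcal C$ to Brownian motion stopped on leaving $\D$, then its loop-erasure converges in law to the $\SLE$ from $0$ in $\D$.
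\end{prop}

The statement in \cite{YY} concerns the loop-erasure of the reversed walk. This has the same law as the reversal of the loop-erasure \cite[Lemma 7.2.1]{Lawler}. We write $\LE$ for loop-erasure.

\begin{lemma}\label{lem:lerw}
In the coupling of Lemma~\ref{lem:walk}(1), let $D\ni z$ be a bounded simply connected domain with locally connected boundary. Let $\tau_n$ be random times at which $Z_n$ is at a vertex, converging almost surely to the exit time $\tau$ of $B$ from $D$. Then $\LE(Z_n[0,\tau_n])$ converges in law to the $\SLE$ from $z$ in $D$.
\end{lemma}

\begin{proof}
Let $f:\D\to D$ be conformal with $f(0)=z$, and let $\gamma$ be the $\SLE$ from $0$ in $\D$. Fix $r<r'<1$.

\emph{Step 1: transfer to the disc.} Keep the edges of $\Gamma_n$ contained in $f(r'\D)$, take the component of $v_n$, and map it by $f^{-1}/r$. The edges become smooth arcs, which leave common ends in distinct directions. So we may replace them by finely inscribed polygonal arcs without creating crossings. If an edge of conductance $c$ is cut into $N$ segments, give each segment conductance $Nc$.

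Call this network $H_n$, and let $o_n\to0$ be the image of $v_n$. Its vertices become dense in $(r'/r)\D$. The successive distinct original vertices visited by its walk form the image of $Z_n$, as long as the walk stays away from the circle of radius $r'/r$.

\emph{Step 2: one graph for all $n$.} Choose $w_n\notin H_n$ within $1/n$ of $o_n$, such that the segments joining $o_n$ to the points of a small disc around $w_n$ meet $H_n$ only at $o_n$. Start from $G_0:=\{0\}$. To obtain $G_n$, add to $G_{n-1}$ the network $R_n(H_n-w_n)$ and one further edge. This edge joins $R_n(o_n-w_n)$ to a vertex of $G_{n-1}$ that is extreme in the direction $o_n-w_n$.

If $R_n$ increases fast enough, no edges cross, $G_{n-1}\subset\D(0,R_n/n)$, and $G:=\bigcup_nG_n$ is a graph as in Proposition~\ref{prop:YY}. For large $n$, all edges added after stage $n$ are attached outside $R_n\overline\D$.

Take $\delta_n:=1/R_n$. Until it leaves $\D$, the walk on $\delta_nG$ is the walk on $H_n-w_n$, apart from an initial piece and some excursions from $o_n-w_n$, all of diameter $O(1/n)$. These change the walk and its loop-erasure by $O(1/n)$ in the metric $\mathsf d$. So Lemma~\ref{lem:walk}(1) verifies the hypothesis of Proposition~\ref{prop:YY}.

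Let $\sigma_n$ be the time of $Z_n$ corresponding to the last original vertex visited before the exit. The loop-erasure on $H_n$ is the subdivided image of $\LE(Z_n[0,\sigma_n])$, followed by part of one edge. Therefore
\begin{equation}\label{eq:inner}
\LE(Z_n[0,\sigma_n])\wto f(r\gamma).
\end{equation}
Also, $\sigma_n$ converges almost surely to the exit time $\sigma^{(r)}<\tau$ of $B$ from $f(r\D)$.

\emph{Step 3: letting $r\uparrow1$.} Let $\alpha_n$ be the first time at which $Z_n$ visits a vertex of $Z_n[\sigma_n,\tau_n]$. The loop-erasures of $Z_n[0,\sigma_n]$ and $Z_n[0,\tau_n]$ agree until they first meet such a vertex. After that, both lie in $Z_n[\alpha_n,\tau_n]$. Hence
\[
\limsup_{n\to\infty}\mathsf d\big(\LE(Z_n[0,\sigma_n]),\LE(Z_n[0,\tau_n])\big)\le\diam B[\alpha^{(r)},\tau],
\]
where $\alpha^{(r)}$ is the first time at which $B$ visits $B[\sigma^{(r)},\tau]$.

As $r\uparrow1$ we have $\sigma^{(r)}\uparrow\tau$. So $B(\alpha^{(r)})\to B_\tau\in\partial D$, which forces $\alpha^{(r)}\to\tau$. Finally, $f(r\gamma)\to f(\gamma)$ uniformly. The lemma follows from \eqref{eq:inner} and the approximation principle.
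\end{proof}

\subsection{Wired Trees}

\begin{definition}\label{def:net}
Let $\Omega$ be a Jordan domain. A \emph{wired network of mesh $\eps$} is given by an $\eps$-fine graph $\Gamma$ and the following data.
\begin{enumerate}
\item[(W1)] A set $V\subset\Omega$ of vertices of $\Gamma$, which contains every vertex with $\rho(v)>\eps$. Each edge of $\Gamma$ with both ends in $V$ lies in $\Omega$, and keeps its conductance.
\item[(W2)] Finitely many weighted \emph{root edges}, each drawn as a curve of diameter at most $4\eps$ from a vertex of $V$ to $\partial\Omega$. Their total conductance at $v$ is at least $\sum_{w\notin V}c_\Gamma(v,w)$.
\end{enumerate}
Its \emph{tree} is the weighted uniform spanning tree, with $\partial\Omega$ regarded as a single root.
\end{definition}

By (W2), the network walk can be obtained by killing the walk on $\Gamma$ and appending a root edge. The killing occurs within $4\eps$ of $\partial\Omega$, and no later than the first step out of $V$. Two facts follow.
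\begin{enumerate}
\item[(a)] If the walk on $\Gamma$ separates a point of $\partial\Omega$ from infinity, it has been killed. Otherwise its trace would lie in $\Omega$ by (W1), whereas $\Omega^c$ is connected and unbounded.
\item[(b)] If it surrounds $(z,r)$ and $\rho(z)>2r+4\eps$, then it shares a vertex with every branch that meets $\overline\D(z,r)$. This is because such a branch leaves $\D(z,2r)$ along edges of the plane graph $\Gamma$.
\end{enumerate}

Consider wired networks with meshes $\eps_n\to0$, vertex sets $V_n$ and trees $\mathcal T_n$. Let $v_l^n\in V_n$ converge to $z_l\in\Omega$. Let $\gamma_l^n$ be the branch of $v_l^n$, and let $\beta_l^n$ be the part of it added at step $l$ of Wilson's algorithm. For $v\in V_n$, follow the branch of $v$ until it reaches the root or a vertex of $\gamma^n_1,\ldots,\gamma^n_k$. Let $\Xi_{n,k}$ be the largest diameter of these initial pieces.

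\begin{prop}\label{prop:wired}
\begin{enumerate}
\item[$(1)$] For each $k$, $(\beta_l^n,\gamma_l^n)_{l\le k}\wto(\beta_l,\gamma_l)_{l\le k}$.
\item[$(2)$] Suppose that $(z_l)$ is dense in $\Omega$ and that $\eps_n\log|V_n|\to0$. Then
\begin{equation}\label{eq:finite}
\lim_{k\to\infty}\limsup_{n\to\infty}\P(\Xi_{n,k}>\eta)=0\quad\text{for all }\eta>0,
\end{equation}
and $\mathcal B(\mathcal T_n)$ converges to a law that depends only on $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We use induction on $k$. By Skorokhod's theorem, we may assume that the first $k-1$ pairs converge almost surely, and we condition on them. Couple the walk $Z_n$ from $v_k^n$ with a Brownian motion $B$ as in Lemma~\ref{lem:walk}. Let $\tau$ be the exit time of $B$ from $D_{k-1}$. Let $\tau_n$ be the time at which $Z_n$ is killed or reaches a vertex of an earlier branch.

For $t<\tau$, the set $B[0,t]$ has positive distance from $\partial D_{k-1}$. So $\liminf\tau_n\ge\tau$. We also have $\limsup\tau_n\le\tau$. This follows from \eqref{eq:loops} and (a) if $B_\tau\in\partial\Omega$, and from \eqref{eq:loops} and (b) otherwise.

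By Wilson's algorithm, $\beta_k^n$ is $\LE(Z_n[0,\tau_n])$, possibly followed by a root edge. If $z_k\in D_{k-1}$, Lemma~\ref{lem:lerw} shows that its conditional law converges to that of $\beta_k$. If $z_k\notin D_{k-1}$, then $\tau=0$ and it shrinks to a point.

The rest of $\gamma_k^n$ is a terminal arc of an earlier branch, and it starts at the end of $\beta_k^n$. The earlier limiting branches are simple, coalesce when they meet, and touch $\partial\Omega$ only at their ends. Hence this arc converges to the rest of $\gamma_k$.

(2) We follow the multiscale argument of Schramm \cite{Schramm}. Fix $r\in(0,1)$. Take $k$ so large that $z_1,\ldots,z_k$ are $(r/2)$-dense in $\Omega$, and then take $n$ large. Put $r_i:=2^{-i}r$, and let $L$ be the last index with $r_L\ge K_0\eps_n$.

Let $N_0:=\{v_1^n,\ldots,v_k^n\}$. For $1\le i\le L$, obtain $N_i$ from $N_{i-1}$ by adding a maximal $r_i$-separated subset of $V_n$, which has at most $Cr_i^{-2}$ points. Let $N_{L+1}:=V_n$. Then $N_i$ is $r_i$-dense in $V_n$ for $i\le L$.

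Fix $1\le i\le L+1$, put $s:=r_{i-1}$, and condition on the branches of $N_{i-1}$. From any $v\in V_n$, with probability at least $p$, the walk is killed or meets these branches by the time it leaves $\D(v,6s)$. If $\rho(v)\le3s$, this follows from (a) and Lemma~\ref{lem:walk}(2) with radius $3s$. Otherwise it follows from (b) and the same lemma with radius $s$.

Each such attempt moves the walk by at most $7s$. So the probability that it travels farther than $t$ before it is stopped is at most $(1-p)^{\lfloor t/(7s)\rfloor}$. By Wilson's algorithm, the same bound holds for the branch of any given vertex, followed until it reaches the branches of $N_{i-1}$ or a root edge.

Apply this to each vertex of $N_i\setminus N_{i-1}$, with $t=t_i:=\sqrt{r_{i-1}}$ for $i\le L$ and $t_{L+1}:=\sqrt r$. The total probability of failure is at most
\[
\sum_{i\ge1}Cr_i^{-2}(1-p)^{\lfloor r_{i-1}^{-1/2}/7\rfloor}+|V_n|\,(1-p)^{\lfloor\sqrt r/(14K_0\eps_n)\rfloor}.
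\]
The second term tends to $0$ as $n\to\infty$, and the first tends to $0$ as $r\to0$. If there is no failure, any branch reaches the root or the branches of $N_0$ through at most one piece from each level. Then $\Xi_{n,k}\le2\sum_it_i+4\eps_n\le C\sqrt r+4\eps_n$. This proves \eqref{eq:finite}.

Let $\mathcal B_{n,k}$ consist of all terminal arcs of $\gamma_1^n,\ldots,\gamma_k^n$ and the constant curves on $\partial\Omega$. It is a continuous function of these branches, so it converges in law by (1). Moreover, $\mathsf d_H(\mathcal B(\mathcal T_n),\mathcal B_{n,k})\le\Xi_{n,k}+4\eps_n$. The approximation principle completes the proof, since the limits of the $\mathcal B_{n,k}$ do not depend on the networks.
\end{proof}

\subsection{Free Trees}

Let $\Omega$ be bounded and convex. Take $\eps_n$-fine diagrams, and define their walls as the sides that meet $\Omega$, intersected with $\overline\Omega$. Consider wired networks on the corner graphs in which $V_n$ is the set of all corners in $\Omega$, and the root edges are the walls joining $V_n$ to $\partial\Omega$.

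The sets $P_a\cap\Omega$ are convex, so the non-empty ones are the faces of the graph of walls. By planar duality, the walls outside $\mathcal T_n$ correspond to a spanning tree $\mathcal T_n^\dagger$ of the sites whose cells meet $\Omega$.

\begin{prop}\label{prop:free}
If $\eps_n\to0$ and $\eps_n\log|V_n|\to0$, then $\big(\mathcal P(\mathcal T_n^\dagger),\mathcal B(\mathcal T_n)\big)$ converges to a law that depends only on $\Omega$.
\end{prop}

The free tree is recovered from its dual already in \cite{Schramm}. We do this with two classical results.
\begin{itemize}
\item \emph{Gehring--Hayman theorem} \cite[Theorem 4.20]{Pom}. There is an absolute constant $K$ with the following property. In a bounded simply connected domain, the hyperbolic geodesic between two points has diameter at most $K$ times that of any curve joining them in the domain.
\item \emph{Uniform kernel convergence} \cite[Theorem 1.8 and Corollary 2.4]{Pom}. Suppose that uniformly bounded simply connected domains converge to a domain in the sense of Carath\'eodory, and that their complements are uniformly locally connected. Then their normalized Riemann maps converge uniformly on $\overline\D$.
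\end{itemize}

\begin{proof}
Fix a dense sequence $(z_l)$. If $f:\D\to D$ is conformal and continuous on $\overline\D$, let $\mathcal G(D)\in\mathcal K$ be the set of images under $f$ of the hyperbolic geodesic segments with ends in $\overline\D$, constant curves included. The set $D_{n,k}:=\Omega\setminus\bigcup_{l\le k}\gamma_l^n$ is a simply connected domain.

\emph{Step 1: $\mathcal G(D_{n,k})\wto\mathcal G(D_k)$, jointly with the branches.} We may assume that the convergence in Proposition~\ref{prop:wired}(1) is almost sure. The complements of the $D_{n,k}$ then converge in Hausdorff distance, which gives Carath\'eodory convergence to $D_k$.

For uniform local connectedness, it suffices to show the following: points $x_n,x_n'\notin D_{n,k}$ with a common limit can be joined outside $D_{n,k}$ by continua whose diameters tend to $0$. This is true for $k=0$, and we use induction on $k$, passing to subsequences as needed.

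If both points lie on $\beta_k^n$, the arc between them shrinks, because $\beta_k$ is simple or constant. If $x_n\in\beta_k^n$ and $x_n'\notin D_{n,k-1}$, their limit is the end of $\beta_k$. So the arc from $x_n$ to the end of $\beta_k^n$ shrinks. That end lies outside $D_{n,k-1}$, and the induction hypothesis applies. It also applies when both points lie outside $D_{n,k-1}$. Thus the Riemann maps converge uniformly, and Step 1 follows.

\emph{Step 2: tree paths are close to geodesics.} Put $D:=D_{n,k}$ and $\eta:=\max(\Xi_{n,k},2\eps_n)$. We claim that
\begin{equation}\label{eq:geo}
\mathsf d_H\big(\mathcal P(\mathcal T_n^\dagger),\mathcal G(D)\big)\le C\eta .
\end{equation}
Let $x,x'\in\Omega$ be interior points of cells, and let $g:[0,1]\to D$ be the geodesic from $x$ to $x'$. Let $a_0,\ldots,a_N$ be the path of $\mathcal T_n^\dagger$ between their sites.

For $1\le t\le N$, deleting the edge $\{a_{t-1},a_t\}$ splits the sites into two classes. Let $U_t$ be the union of the cells in the class of $a_t$, and let $U_t'$ be the union of the cells in the other class. Then $U_1\supseteq\cdots\supseteq U_N\ni x'$, and $x\notin U_1$.

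By the duality of cuts and cycles, the part of $U_t\cap U_t'$ in $\Omega$ consists of the wall between $a_{t-1}$ and $a_t$ and the branches of $\mathcal T_n$ from its two ends, followed until they merge or reach $\partial\Omega$. A branch that leaves $D$ never returns to it. Hence $U_t\cap U_t'\cap D$ is path connected, has diameter at most $3\eta$, and contains the midpoint of that wall.

Let $s_t$ be the first time at which $g$ lies in $U_t$, and put $s_0:=0$ and $s_{N+1}:=1$. These times are non-decreasing, and $g(s_t)\in U_t\cap U_t'\cap D$ for $1\le t\le N$. For $0\le t\le N$, we can therefore join $g(s_t)$ to $g(s_{t+1})$ by a curve in $D$ of diameter at most $7\eta$, passing through the interior of $P_{a_t}$.

By the Gehring--Hayman theorem, $g[s_t,s_{t+1}]$ lies within $C\eta$ of $y_{a_t}$. So $g$ is within $\mathsf d$-distance $C\eta$ of the tree path. Every tree path arises in this way, and the geodesics considered are dense in $\mathcal G(D)$. This proves \eqref{eq:geo}.

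The proposition follows from Step 1, \eqref{eq:geo} and \eqref{eq:finite}, by the approximation principle applied to $(\mathcal G(D_{n,k}),\mathcal B_{n,k})$.
\end{proof}

\begin{remark}[Identification of the limits]\label{rem:lattice}
The lattice $\delta\mathbb Z^2$ with equal weights is a $\delta$-fine diagram, and all its conductances are $1$. For the wired lattice tree, take $V:=\{v:\rho(v)>\delta\}$ and one root edge of unit conductance for each edge leaving $V$. For the free lattice tree, take the squares that meet $\Omega$ and give every wall unit conductance. Propositions~\ref{prop:wired} and~\ref{prop:free} apply to these networks. Their limits are therefore $\mathcal W_\Omega$ and $(\mathcal F_\Omega,\mathcal W_\Omega)$.
\end{remark}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proofs of Lemma~\ref{lem:paths} and Theorem~\ref{thm:rank}}\label{sec:pfrank}

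\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Two distinct matchings treat some $X_i$ differently. As a function of $x=X_i$, the difference of their costs is, up to sign and an additive constant,
\[
|x-y_j|^2-|x-y_k|^2\quad(j\neq k)\qquad\text{or}\qquad|x-y_j|^2-\dist(x,S)^2 .
\]
Almost every $x$ has a unique nearest point $s(x)\in S$, and the second function has gradient $2(s(x)-y_j)\ne0$ there. Both functions are locally Lipschitz with non-zero gradient almost everywhere, so their level sets are null. Thus ties have probability zero, for any number of sample points.

The components of $M_0\triangle M_j$ are alternating paths and cycles. Suppose that one of them does not contain $y_j$. We may switch it in $M_0$, and also in $M_j$, obtaining admissible matchings. The two changes in cost are opposite, which contradicts the unique optimality of $M_0$ and $M_j$. Since $y_j$ has degree one in $M_0\triangle M_j$ if $j\in J$, and degree zero otherwise, the second assertion follows.

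In the reservoir model, $M_j$ is admissible for the full problem, where it costs $C_j+\dist(y_j,S)^2$. This is at least $C_0$. Equality holds exactly when $M_j=M_0$, that is, when $j\notin J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Add the sample point $X_{m+1}$ and solve the enlarged problem. Charge each sample point the squared distance to the site to which it is sent. By the discussion after \eqref{eq:Phi}, the charge of $X_{m+1}$ is almost surely $|\nabla\Phi(X_{m+1})|^2/4$.

The $m+1$ charges are exchangeable. In the free model their sum is $\sum_i|X_i-\hat R_n(X_i)|^2=nW_2^2(\mu_n,\nu_n)$. In the reservoir model it is at most $nW_2^2(\mu_n,\nu_n)+(\diam\Omega)^2$, since we may use \eqref{eq:assign} and leave $X_{n+1}$ unmatched. As $X_{m+1}$ is independent of $\Phi$, and $|\nabla\Phi|\le2\diam\Omega$ on $\Omega$, we get
\[
\E\int_\Omega|\nabla\Phi|^4\,dx\le C\,\E\int_\Omega|\nabla\Phi|^2\,d\mu\le C\big(\E W_2^2(\mu_n,\nu_n)+n^{-1}\big)\le C(\lambda_n+n^{-1/2}).
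\]
On a bounded convex planar domain, Morrey's inequality bounds the oscillation of $\Phi$ by $C\|\nabla\Phi\|_{L^4}$. This settles the free model. In the reservoir model, $\psi_j\le\rho(y_j)^2$ gives $\Phi=0$ on $\Omega^c$. So we may apply Morrey's inequality on a disc containing $\Omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}\label{sec:pfexact}

Put $b_a:=\dist(y_a,S)^2$ in the reservoir model, and $b_1:=0$ in the free model. Then $\psi_a=b_a$ for all sites $a\notin J$. Let $P_S:=\bigcup_{s\in S}P_s$.

\emph{Step 1: shortest paths.} For $j\in J$ and a site $a\ne j$, let
\[
\ell(j,a):=|X_{i(j)}-y_a|^2-|X_{i(j)}-y_j|^2
\]
be the cost of moving $X_{i(j)}$ from $j$ to $a$. The path in Lemma~\ref{lem:paths} ends either at a grid point outside $J$ or at a sample point that is sent to $S$. Hence
\begin{equation}\label{eq:short}
-\psi_j=C_j-C_0=\min\Big\{\sum_{t=1}^{N}\ell(a_{t-1},a_t)-b_{a_N}\Big\}.
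\end{equation}
The minimum is over sequences of distinct sites with $a_0=j$, $a_1,\ldots,a_{N-1}\in J$ and $a_N\notin J$. The minimizer is almost surely unique, and its second site is $\pi(j)$.

Every cycle in $J$ has positive $\ell$-length, because $M_0$ is the unique optimum. So allowing repeated sites changes neither the minimum nor the minimizer. It follows that the tail of a minimizer is a minimizer. Thus $\pi$ is a forest, and $M_j$ has the stated form. It also follows that
\[
-\psi_j\le\ell(j,a)-\psi_a\quad\text{for all }a\ne j,\quad\text{with equality at }a=\pi(j).
\]
This says that $X_{i(j)}\in P_j\cap P_{\pi(j)}$, and proves (1).

In the reservoir model, suppose that $X_i$ is unmatched in $M_0$. By (1), it is also unmatched in each $M_k$. Adding the pair $(X_i,y_k)$ to $M_k$ gives
\[
C_k+|X_i-y_k|^2-\dist(X_i,S)^2\ge C_0 .
\]
Since this holds for every $k$, we have $X_i\in P_S$.

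\emph{Step 2: the converse.} Now fix an arbitrary set $J\subseteq[n]$, equal to $\{2,\ldots,n\}$ in the free model. Fix also an injection $i:J\to[m]$ and a forest $\varpi$ on $J$. Let $\psi$ be any vector with $\psi_a=b_a$ outside $J$, and define $\Phi$ and the cells by \eqref{eq:Phi}. Suppose that
\begin{equation}\label{eq:cert}
X_{i(j)}\in P_j\cap P_{\varpi(j)}\ \ (j\in J),\qquad X_l\in P_S\ \ (l\notin i(J)),\qquad\psi_j<b_j\ \ (j\in J).
\end{equation}
The last two conditions are omitted in the free model. By Step 1 and Lemma~\ref{lem:paths}, the true values of $(J,i,\pi,\psi)$ satisfy \eqref{eq:cert}. We claim that, outside the null set of ties, no other values do.

We have $|x-y_k|^2\ge\Phi(x)+\psi_k$. In the reservoir model we also have $\dist(x,S)^2\ge\Phi(x)$ and $b_k\ge\psi_k$. Put
\[
\Sigma:=\sum_{l\le m}\Phi(X_l)+\sum_{k\le n}\psi_k .
\]
Every admissible matching of the problem without $y_j$ then costs at least $\Sigma-\psi_j$. By \eqref{eq:cert}, equality holds for the matching obtained from $i$ by shifting along the $\varpi$-orbit of $j$.

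In the same way, $i$ itself attains the lower bound $\Sigma$ for $C_0$. So $C_0-C_j=\psi_j$. By uniqueness, these matchings are $M_j$ and $M_0$. Hence $J$ and $i$ are the true ones and $\varpi=\pi$, as claimed.

\emph{Step 3: change of variables.} Keep $(J,i,\varpi)$ fixed. Write $X_{i(j)}$ in orthonormal coordinates $(t_j,u_j)$, with $t_j$ in the direction of $y_{\varpi(j)}-y_j$. The first condition in \eqref{eq:cert} implies
\[
\psi_j-\psi_{\varpi(j)}=2\,|y_j-y_{\varpi(j)}|\,t_j+|y_j|^2-|y_{\varpi(j)}|^2,\qquad j\in J .
\]
Order $J$ by the number of steps to the root. These equations then define a triangular affine bijection $(t_j)_{j\in J}\mapsto\psi_J:=(\psi_j)_{j\in J}$, with Jacobian $\prod_j2|y_j-y_{\varpi(j)}|$.

Given $\psi_J$, the constraints in \eqref{eq:cert} decouple. Each $u_j$ ranges over a set of measure $\mathrm{length}(P_j\cap P_{\varpi(j)}\cap\Omega)$, and each unmatched sample point ranges over $P_S\cap\Omega$. By Step 2, the probability that the true values are $(J,i,\varpi)$ and that $\psi_J\in d\psi_J$ is therefore
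\begin{equation}\label{eq:density}
\mu(P_S)^{m-|J|}\prod_{j\in J}\frac{c(j,\varpi(j))}{2\,\mathrm{area}(\Omega)}\;d\psi_J .
\end{equation}
In the reservoir model this holds on $\{\psi_j<b_j\text{ for all }j\in J\}$. In the free model it holds on all of $\R^J$, and the first factor is $1$. The expression does not depend on $i$, and it depends on $\varpi$ only through the product. This proves (2).

\emph{Step 4: no degenerate cells.} Suppose that three distinct cells $P_j,P_a,P_b$, with $j\in J$, share a segment. The line of this segment is determined by $\psi_a$ and $\psi_b$, and it then determines $\psi_j$. By \eqref{eq:density} and Fubini's theorem, this event has probability zero.

The cells with non-empty interior cover the plane, and an interior point of one of them lies in no other cell. So any segment in a cell with empty interior has a subsegment that also lies in two cells with non-empty interior. If (3) failed, applying this to $P_j\cap P_a$ would produce three cells, including $P_j$, that share a segment. This proves (3). \qed

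\subsection{Proof of Theorem~\ref{thm:wired}}\label{sec:pfwired}

\emph{Step 1: a discrete reservoir.} For $\theta>0$, choose a locally finite set $S_\theta\subset\Omega^c$ that is $\theta$-dense in $\Omega^c$. Then $\rho\le\dist(\cdot,S_\theta)\le\rho+\theta$.

Fix $n$ and let $\theta\to0$. The cost of each matching converges to its cost for the reservoir $\Omega^c$. By Lemma~\ref{lem:paths}, almost surely the optimal matchings are eventually the same for the two reservoirs. Also $\psi$ converges, and $\Phi$ converges uniformly on $\R^2$. The limits satisfy $\psi_j<\rho(y_j)^2$ for $j\in J$, and $\sup|\Phi|\le\omega_n$.

We can therefore choose a deterministic $\theta=\theta_n$, with $2\theta\diam\Omega+\theta^2<\sqrt\theta$, such that the following holds with probability at least $1-1/n$. The matchings $M_0,\ldots,M_n$ are the same for both reservoirs, and the model with reservoir $S_\theta$ satisfies $\sup|\Phi|\le\omega_n+1/n$ and
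\begin{equation}\label{eq:gap}
\psi_j<\rho(y_j)^2-\sqrt\theta\quad\text{for all }j\in J .
\end{equation}
From now on we work with the reservoir $S_\theta$. Put $\eps_n:=2(\sup|\Phi|)^{1/2}$. By Theorem~\ref{thm:rank}, $\eps_n\to0$ in probability, and under \eqref{eq:rate} also $\eps_n\log n\to0$ in probability. Both $\eps_n$ and the event \eqref{eq:gap} are functions of the grid and $\psi$, on which we now condition.

\emph{Step 2: the wired network.} Assume \eqref{eq:gap}. Evaluating $\Phi$ at $y_a$ gives $\psi_a\le\eps_n^2/4$ for every site. So for $x\in P_a$,
\[
|x-y_a|^2=\Phi(x)+\psi_a\le\eps_n^2 .
\]
Discard the sites whose cells have empty interior; this changes no other cell. We obtain an $\eps_n$-fine diagram. By Theorem~\ref{thm:exact}(2) and (3), it retains $J$ and every site $a$ with $c(j,a)>0$ for some $j\in J$. Let $\Gamma$ be its site graph, and let $V:=\{y_j:j\in J\}$.

For $j\in J$ and $w\notin\Omega$, \eqref{eq:gap} gives
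\begin{equation}\label{eq:out}
|w-y_j|^2-\psi_j>\sqrt\theta>\theta^2\ge\Phi(w).
\end{equation}
Hence $P_j\subset\Omega$, and the weights $c(j,a)$ are the conductances of $\Gamma$.

We next check (W1). A grid point $y_k\notin V$ satisfies $\rho(y_k)^2\le b_k=\psi_k\le\eps_n^2$. So $V$ contains every vertex with $\rho>\eps_n$. Suppose that an edge between $j,k\in J$ contains a point $w=ty_j+(1-t)y_k$ outside $\Omega$. For $x\in P_j\cap P_k$, \eqref{eq:out} gives
\begin{align*}
\Phi(x)&=t\big(|x-y_j|^2-\psi_j\big)+(1-t)\big(|x-y_k|^2-\psi_k\big)\\
&=|x-w|^2+t\big(|w-y_j|^2-\psi_j\big)+(1-t)\big(|w-y_k|^2-\psi_k\big)>|x-w|^2+\sqrt\theta .
\end{align*}
But $\Phi(x)\le\dist(x,S_\theta)^2\le(|x-w|+\theta)^2$ and $|x-w|\le\diam\Omega$. This contradicts the choice of $\theta$, so (W1) holds.

Finally, each edge of $\Gamma$ from $y_j\in V$ to a vertex outside $V$ becomes a root edge with the same conductance. We draw it as a shortest segment from $y_j$ to $\partial\Omega$, which has length at most $3\eps_n$. This gives (W2).

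\emph{Step 3: conclusion.} By Theorem~\ref{thm:exact}(2), $\pi$ is conditionally distributed as the tree of this wired network, and $|V|\le n$. By Theorem~\ref{thm:exact}(1), $\Delta_j$ visits the grid points of the orbit of $j$ in order, and $|X_{i(k)}-y_k|\le\eps_n$ for $k\in J$. So for $j\in J$, both $\Delta_j$ and the curve through its grid points are within $\mathsf d$-distance $C\eps_n$ of the branch of $y_j$. For $j\notin J$, they are within $\eps_n$ of a constant curve on $\partial\Omega$.

Every subsequence has a further subsequence along which, almost surely, \eqref{eq:gap} eventually holds, $y_{j_l}\to z_l$, and $\eps_n\to0$. Under \eqref{eq:rate} we may also require $\eps_n\log n\to0$. Along it, Proposition~\ref{prop:wired} and Remark~\ref{rem:lattice} show that the conditional laws converge almost surely to the stated limits. Bounded convergence completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:free}}\label{sec:pffree}

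Condition on the grid and $\psi$. Adding a constant to all the $\psi_j$ leaves the cells unchanged, so we may assume $|\Phi|\le\omega_n$ on $\overline\Omega$. Evaluating $\Phi$ at $y_j$ gives $\psi_j\le\omega_n$.

Add a locally finite set of new sites that is $\sqrt{\omega_n}$-dense in $\R^2$, and give each of them the weight $-2\omega_n$. For a new site $s$, we have $|x-s|^2+2\omega_n>\Phi(x)$ on $\overline\Omega$. So the new cells avoid $\overline\Omega$, and the diagram is unchanged there.

The enlarged minimum in \eqref{eq:Phi} is at most $3\omega_n$ everywhere. Hence $|x-y_a|^2\le4\omega_n$ on every cell $P_a$ of the enlarged diagram. After discarding the cells with empty interior, we have an $\eps_n$-fine diagram with $\eps_n:=2\sqrt{\omega_n}$. By Theorem~\ref{thm:exact}(2) and (3), its cells that meet $\Omega$ are exactly those of the $n$ grid points.

By Theorem~\ref{thm:exact}, $T_n$ is the weighted uniform spanning tree with conductances $c(j,k)$. Taking complements, $T_n^*$ is the weighted uniform spanning tree of the graph of walls, wired at $\partial\Omega$, with conductances
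\[
\frac1{c(j,k)}=\frac{|y_j-y_k|}{\mathrm{length}(P_j\cap P_k\cap\Omega)} .
\]
Walls with both ends on $\partial\Omega$ are loops of this graph and can be ignored.

Let $\Gamma$ be the corner graph of the enlarged diagram, and let $V$ be the set of corners in $\Omega$. By convexity, a side with both ends in $V$ lies in $\Omega$, so the conductance above equals $c_\Gamma$. This gives (W1). A side with exactly one end in $V$ is cut at $\partial\Omega$ and becomes a root edge. Cutting it can only increase its conductance, which gives (W2). Also $|V|\le n^3$, since each corner is determined by three cells.

Thus $T_n^*$ is the tree of a wired network of the kind considered in Proposition~\ref{prop:free}, and $T_n$ is its dual. By Theorem~\ref{thm:rank}, $\eps_n\to0$ in probability, and under \eqref{eq:rate} also $\eps_n\log n\to0$ in probability. Each $z_l$ is within $2\eps_n$ of a corner.

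We now pass to subsequences as in Step 3 of Section~\ref{sec:pfwired}. Part (1) follows from Proposition~\ref{prop:wired}(1), and part (2) from Proposition~\ref{prop:free} and Remark~\ref{rem:lattice}. \qed

\end{document}
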